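\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\J}{\mathcal{J}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title[Entire solutions and arbitrary minimal submanifolds]{Entire solutions to Ginzburg--Landau equations and arbitrary minimal submanifolds of codimension 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the magnetic Ginzburg--Landau system
\[
-\eps^2(\nabla-iA)^2u=\tfrac\lambda2(1-|u|^2)u,\qquad \eps^2d^*dA=\br{(\nabla-iA)u,iu}
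\]
in $\R^n$, for any $n\geq4$ and $\lambda>0$. We prove that every properly embedded, oriented minimal submanifold $M$ of codimension 2 is the locally smooth limit, as $\eps\to0$, of the zero sets of entire solutions with polynomial energy growth. Nothing is assumed on the curvature, the ends or the Jacobi fields of $M$. If $M$ is stable, so are the solutions. In particular, the classification of stable self-dual solutions in $\R^4$ fails when quadratic energy growth is relaxed to polynomial growth. The main tool is a Runge-type theorem for the nonlinear system. At infinity our solutions are in the normal phase, with an unbounded magnetic field.
\end{abstract}
\maketitle

\section{Introduction}

For a function $u\colon\R^n\to\C$ and a real 1-form $A$, put $\nabla^A=\nabla-iA$ and $\Delta^A=(\nabla-iA)^2$. The magnetic Ginzburg--Landau energy with coupling constant $\lambda>0$ is
\begin{equation}\label{energy}
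E_\eps(u,A)=\int e_\eps(u,A),\qquad e_\eps(u,A)=\frac12\Big(|\nabla^Au|^2+\eps^2|dA|^2+\frac{\lambda}{4\eps^2}(1-|u|^2)^2\Big).
\end{equation}
Writing $\br{v,w}=\mathrm{Re}(v\bar w)$, its critical points solve
\begin{equation}\label{GL}
\begin{cases}
-\eps^2\Delta^Au=\frac\lambda2(1-|u|^2)u,\\
\eps^2d^*dA=\br{\nabla^Au,iu}
\end{cases}\quad\text{in }\R^n.
\end{equation}
The case $\lambda=1$ is called self-dual. A solution, or a minimal submanifold, is \emph{stable} if its second variation is non-negative on compactly supported perturbations.

For $n=2$ and $\eps=1$ there is a vortex of degree one \cite{BC},
\begin{equation}\label{vortex}
U_0=(u_0,A_0)=\big(f(r)e^{i\theta},\,g(r)d\theta\big).
\end{equation}
It is smooth, $f'(0)>0$, $f>0$ for $r>0$, and $1-f$, $1-g$ decay exponentially with all their derivatives. We denote its energy by $c_\lambda$.

\subsection*{Minimal submanifolds as concentration sets}
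Pigati and Stern \cite{PS} proved that self-dual solutions with bounded energy on a closed manifold concentrate, as $\eps\to0$, on a stationary integral varifold of codimension 2. The converse question in $\R^n$ asks which minimal submanifolds arise from entire solutions. Badran and del Pino \cite{BdP} showed that in $\R^4$ this is the case for $M\times\{0\}$, where $M\subset\R^3$ is a complete, embedded, non-degenerate minimal surface of finite total curvature. Their proof, like that of \cite{dPKW} for the Allen--Cahn equation, depends on the structure of the ends and on a global inverse of the Jacobi operator. For a general minimal submanifold neither is available.

\subsection*{Main results}
Throughout, $n\geq4$ and $\lambda>0$ are arbitrary. Let $\mathcal P$ be the space of 1-forms $P$ with polynomial coefficients such that $\Delta P=0$ and $d^*P=0$. These solve the source-free Maxwell equation $d^*dP=0$. We call a smooth entire solution \emph{confined} if
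\[
|u|\leq1,\qquad u,\ \nabla^Au,\ d(A-P)\in L^2(\R^n)\quad\text{for some }P\in\mathcal P.
\]
The energy of a confined solution in the ball $B_r$ grows at most polynomially in $r$.

\begin{theorem}\label{main}
Let $M\subset\R^n$ be a smooth, properly embedded, oriented minimal submanifold of codimension $2$, without boundary and not necessarily connected. For all small $\eps>0$ there is a confined solution $(u_\eps,A_\eps)$ of \eqref{GL} such that, as $\eps\to0$,
\[
u_\eps^{-1}(0)\to M\quad\text{in }C^\infty_{\rm loc},\qquad e_\eps(u_\eps,A_\eps)\,dx\rightharpoonup c_\lambda\mathcal H^{n-2}|_M,
\]
and $|u_\eps|\to1$ locally uniformly in $\R^n\setminus M$. If $M$ is stable, the solutions can be chosen stable.
\end{theorem}

Completeness plays no role. Theorem \ref{main} follows from a local statement, which also gives the profile of the solutions.

\begin{theorem}\label{local}
Let $\Sigma\subset\R^n$ be a closed embedded submanifold of codimension $2$ with an orthonormal normal frame $(\nu_1,\nu_2)$. Assume that $\Sigma$ is minimal in $B_{R+3}$, and fix $m\in\mathbb N$. There is $\delta>0$ such that for all small $\eps$ system \eqref{GL} has a confined solution with the following properties in $B_R$.
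\begin{enumerate}
\item At the points $x=y+z_1\nu_1(y)+z_2\nu_2(y)$ with $y\in\Sigma$ and $|z|<\delta$, in a suitable gauge,
\[
u_\eps(x)=u_0(z/\eps)+O(\eps),\qquad A_\eps(x)=\eps^{-1}\sum_\alpha A_{0\alpha}(z/\eps)\,\nu_\alpha(y)+O(1).
\]
\item The zero set of $u_\eps$ is a normal graph over $\Sigma$ of size $O(\eps^2)$ in $C^m$.
\item $|u_\eps|\to1$ locally uniformly off $\Sigma$, and $e_\eps\,dx\rightharpoonup c_\lambda\mathcal H^{n-2}|_\Sigma$.
\end{enumerate}
If $\Sigma\cap B_{R+3}$ is stable, the solution can be chosen stable in all of $\R^n$.
\end{theorem}

Badran \cite{B} proved that a stable self-dual solution in $\R^4$ with quadratic energy growth solves the first order vortex equations for some constant orthogonal complex structure. Its zero set is then a holomorphic curve. His result is modelled on a theorem of Micallef \cite{M} for parabolic minimal surfaces, which Li, Wu and Zhou \cite{LWZ} have extended to all complete oriented stable ones. Stable Allen--Cahn solutions in $\R^3$ are also classified with no growth hypothesis \cite{CFFFS,LLWWWW}. For system \eqref{GL}, some hypothesis at infinity has to remain.

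\begin{corollary}\label{cor}
For $n=4$ and $\lambda=1$ there are stable entire solutions, with polynomial energy growth and $u\not\equiv0$, whose zero set is not holomorphic for any constant orthogonal complex structure.
\end{corollary}

Indeed, apply Theorem \ref{main} to the stable surface $\{x_3=x_4=0\}\cup\{x_2=0,\ x_4=1\}$. The two planes have exactly one direction in common, so no complex structure preserves both. Since the orthogonal complex structures form a compact set, $u_\eps^{-1}(0)$ is not holomorphic for small $\eps$.

These results rest on an approximation theorem. Let $\Omega$ be a ball and $\omega$ a smooth 2-form with compact support in $\Omega$. Consider the problem with external current $d^*\omega$,
\begin{equation}\label{forced}
\begin{cases}
-\Delta^Au=\frac\lambda2(1-|u|^2)u,\quad d^*dA=\br{\nabla^Au,iu}+d^*\omega&\text{in }\Omega,\\
u=0,\quad \iota_{\bf n}dA=0&\text{on }\partial\Omega,
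\end{cases}
\end{equation}
where $\bf n$ is the outer normal. A solution is \emph{non-degenerate} if the second variation of $E_1$, as a form on $H^1_0(\Omega,\C)\times H^1(\Omega,\R^n)$, has only infinitesimal gauge transformations in its null space. It is \emph{strictly stable} if in addition this form is non-negative.

\begin{theorem}\label{runge}
Let $(u,A)\in C^\infty(\overline\Omega)$ be a non-degenerate solution of \eqref{forced} with $u\not\equiv0$. Let $B$ be a ball with $\overline B\subset\Omega\setminus\operatorname{supp}\omega$. Then, up to gauge, $(u,A)$ is the limit in $C^\infty_{\rm loc}(B)$ of confined solutions of \eqref{GL} with $\eps=1$. If $(u,A)$ is strictly stable, they can be chosen stable.
\end{theorem}

Let us state the limits of these results. The convergence is local, and our magnetic fields are unbounded at infinity. We therefore do not recover the global description of the solutions in \cite{BdP}. We do not decide which $M$ arise from solutions with bounded magnetic field, nor whether the stable ones among such solutions in $\R^4$ satisfy the vortex equations.

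Besides \cite{BdP}, entire solutions in $\R^4$ have been built near special surfaces by Liu, Ma, Wei and Wu \cite{LMWW} and by Liu, Wei and Ye \cite{LWY}. Badran \cite{B} obtained all algebraic curves as zero sets. On closed manifolds, non-degenerate minimal submanifolds are treated by Brendle \cite{Br}, De Philippis and Pigati \cite{DPP}, and Badran and del Pino \cite{BdP2}. We take from \cite{BdP} the approximation in Fermi coordinates and the use of the gauge-corrected linearised operator.

Enciso and Peralta-Salas \cite{EP} used Runge approximation for a linear equation to produce entangled vortex lines. Our proof of Theorem \ref{runge} also draws on two known principles of linear theory. Strong magnetic fields confine and act as Dirichlet walls \cite{AHS,HH}, and sets of small capacity are invisible \cite{RT}.

\section{Preliminaries}

If $(u,A)$ solves \eqref{GL} with $\eps=1$, then $(u(x/\eps),\eps^{-1}A(x/\eps))$ solves \eqref{GL}. From now on we use the equations with $\eps=1$ and dilate the geometry by $1/\eps$. We identify 1-forms with vector fields and sum over repeated indices $\alpha,\beta\in\{1,2\}$. For $U=(u,A)$ set
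\[
h(u)=\tfrac\lambda2(1-|u|^2),\quad j(U)=\br{\nabla^Au,iu},\quad S(U)=\big(-\Delta^Au-h(u)u,\ d^*dA-j(U)\big).
\]
The first component of $S$ is denoted $S_1$, and $\|\cdot\|$ is an $L^2$ norm.

\subsection{Gauge invariance}
The infinitesimal gauge action is $\Theta_U\gamma=(iu\gamma,d\gamma)$. Its formal adjoint is $\Theta_U^*(\phi,a)=d^*a+\br{\phi,iu}$. For every $U$,
\begin{equation}\label{gauge}
\Theta_U^*S(U)=0,\qquad S'(U)\Theta_U\gamma=(i\gamma S_1(U),0),\qquad \Theta_U^*\Theta_U=-\Delta+|u|^2.
\end{equation}

\subsection{The linearised operator}
The second variation at $U$ in the direction $\Phi=(\phi,a)$ is
\begin{equation}\label{q}
q_U(\Phi)=\int|\nabla^A\phi-iau|^2-2\br{\nabla^Au,ia\phi}+\lambda\br{u,\phi}^2-h(u)|\phi|^2+|da|^2.
\end{equation}
The form $Q_U(\Phi)=q_U(\Phi)+\|\Theta_U^*\Phi\|^2$ corresponds to the symmetric elliptic operator $L_U=S'(U)+\Theta_U\Theta_U^*$, namely
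\begin{equation}\label{L}
L_U\begin{pmatrix}\phi\\a\end{pmatrix}=\begin{pmatrix}-\Delta^A\phi-h(u)\phi+\lambda\br{u,\phi}u+\br{iu,\phi}iu+2i\,a\cdot\nabla^Au\\ -\Delta a+|u|^2a-2\br{\nabla^Au,i\phi}\end{pmatrix}.
\end{equation}
The terms other than $-\Delta^A\phi$ and $-\Delta a$ form its \emph{potential}. The potential is uniformly positive where $1-|u|$ and $\nabla^Au$ are small.

\subsection{The planar case}
Let $t$ be the variable of $\R^2$, and regard $U_0(t)$ as a solution on $\R^2\times\R^{n-2}$. Let $\sL$ be the action of $L_{U_0}$ on pairs that depend on $t$ only. On the last $n-2$ components of $a$ it equals $-\Delta_t+f^2$. Its kernel contains
\[
\sV_\alpha=(\nabla_\alpha^{A_0}u_0,\ \iota_{\partial_\alpha}dA_0),\qquad\alpha=1,2.
\]
These pairs are even in $t$ and satisfy $\Theta^*_{U_0}\sV_\alpha=0$ and $\int\sV_\alpha\cdot\sV_\beta=c_0\delta_{\alpha\beta}$, with $c_0>0$.

Gustafson and Sigal \cite{GS} proved that, for every $\lambda>0$, the planar operator $S'(U_0)$ is bounded below by a positive constant on the $L^2$-orthogonal complement of the gauge and translation modes. Since also $-\Delta_t+f^2\geq c>0$, it follows that
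\begin{equation}\label{coercive}
\int_{\R^2}\sL\Phi\cdot\Phi\geq c\int_{\R^2}|\Phi|^2\qquad\text{if }\Phi\perp\sV_1,\sV_2.
\end{equation}
The potential is positive at infinity. Hence weighted energy estimates and elliptic regularity show that the inverse $\sL^{-1}$ on $\{\sV_1,\sV_2\}^\perp$ acts continuously on Schwartz pairs. The same holds for $(-\Delta_t+f^2)^{-1}$.

Write $dA_0=\sB\,dt^1\wedge dt^2$, and for a function $w(t)$ put $\sJ w=(0,d^*(w\,dt^1\wedge dt^2))$. Integration by parts gives
\begin{equation}\label{pairing}
\int\sJ w\cdot\sV_\beta=\int w\,\partial_\beta\sB.
\end{equation}
As $\sB$ is radial and not constant, we can fix a radial $\kappa\in C_c^\infty(\R^2)$ with $\int\partial_\alpha\kappa\,\partial_\beta\sB=c_0\delta_{\alpha\beta}$.

\section{Outline of the proof}

We do not try to follow $M$ to infinity. We close up a large piece of it and hold the non-minimal part in place by an external current. The steps are these.
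\begin{itemize}
\item Build a vortex tube around $\Sigma$, to all orders in $\eps$, with a current that vanishes near $B_R$. Choose a free term in the current so that the reduced operator on $\Sigma$ is invertible, and positive in the stable case.
\item Correct the approximation to a non-degenerate solution of \eqref{forced}.
\item With $\eps$ fixed, move the current onto finitely many planes of codimension 2. They have zero capacity and do not disconnect space. Away from them, Runge's theorem replaces the external potential by an element of $\mathcal P$, whose field we make very large outside $\Omega$.
\item Show that the magnetic Laplacians of these polynomial potentials converge to the Dirichlet operator of \eqref{forced}. Conclude by degree theory.
\end{itemize}

\section{The approximate solution}\label{sec:app}

Let $\Sigma$ be as in Theorem \ref{local}, with inclusion $X$. We write $\mathcal A_\alpha$ for its shape operators, $H=H^\alpha\nu_\alpha$ for its mean curvature and $\varpi=d\nu_1\cdot\nu_2$. Let
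\[
\J_\Sigma\psi=-\Delta^\perp\psi-\operatorname{tr}(\mathcal A_\alpha\mathcal A_\beta)\psi^\alpha\nu_\beta,
\]
which is the Jacobi operator where $H=0$. Since $\R^n$ contains no closed minimal submanifold, every component of $\Sigma$ leaves $B_{R+3}$. We will use unique continuation from open sets for systems with principal part $-\Delta$ \cite{Ar}.

\subsection{First local approximation}
Near $\Sigma/\eps$ we use the coordinates $x=\eps^{-1}X(y)+t^\alpha\nu_\alpha(y)$, and we let $(r,\theta)$ be the polar coordinates of $t$. One-forms are treated as $\R^n$-valued functions. The Euclidean gradient and Laplacian are
\begin{equation}\label{grad}
\nabla=\nu_\alpha\partial_\alpha+\eps(1-\eps t^\alpha\mathcal A_\alpha)^{-1}(\nabla_\Sigma-\varpi\,\partial_\theta),\qquad \Delta=\Delta_t-\eps H^\alpha\partial_\alpha+O(\eps^2).
\end{equation}
Let $\mathcal S$ be the space of pairs on $\Sigma\times\R^2$ that are smooth in $y$ and Schwartz in $t$. For $\Phi\in\mathcal S$ and a normal field $\psi$ we write
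\[
\Pi\Phi=c_0^{-1}\Big(\int\Phi\cdot\sV_\alpha\,dt\Big)\nu_\alpha,\qquad \psi\sV=\psi^\alpha\sV_\alpha.
\]

The first approximation is $U^0=(f(r)e^{i\theta},g(r)d\theta)$, where $r$ and $\theta$ are viewed as functions of $x$. Up to rapidly decaying terms it is a pure gauge for large $t$. So $S(U^0)$ expands in powers of $\eps$ with coefficients in $\mathcal S$. By \eqref{grad},
\begin{equation}\label{first}
S(U^0)=\eps\big(H\sV+(0,a^\top)\big)+O(\eps^2),\qquad a^\top\text{ tangent to }\Sigma.
\end{equation}

\subsection{Improvement to all orders}

\begin{lemma}\label{formal}
Given $s\in C^\infty(\Sigma)$, there are $\Phi_k\in\mathcal S$ and normal fields $b_k$ such that the formal series
\[
U=U^0+\sum_{k\geq1}\eps^k\Phi_k,\qquad \omega=\Big(\sum_{k\geq1}\eps^kb_k^\alpha\partial_\alpha\kappa+\eps^2s\kappa\Big)\nu_1\wedge\nu_2
\]
satisfy $S(U)=(0,d^*\omega)$. The values of $\Phi_k$ and $b_k$ at $y$ are smooth functions of a finite jet of $(X,\nu_1,\nu_2,s)$ at $y$. Moreover $b_1=H$ and $b_2=0$, while $\Phi_1$ and $\Phi_2-s\sL^{-1}\sJ\kappa$ do not depend on $s$.
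\end{lemma}

\begin{proof}
Suppose that the $\Phi_l$ and $b_l$ with $l<k$ leave an error $S(U)-(0,d^*\omega)=\eps^kE_k+O(\eps^{k+1})$. By \eqref{gauge} and $d^*d^*=0$, we have $\Theta_{U_0}^*E_k=0$. Set
\[
b_k=\Pi E_k,\qquad\Phi_k=\sL^{-1}\big(\sJ(b_k^\alpha\partial_\alpha\kappa)-E_k\big),
\]
which is allowed by \eqref{pairing}. Since $\Theta_{U_0}^*\sL=(-\Delta_t+f^2)\Theta_{U_0}^*$, we get $\Theta_{U_0}^*\Phi_k=0$. Thus $S'(U_0)\Phi_k=\sL\Phi_k$, and the error of order $\eps^k$ is cancelled.

Formula \eqref{first} gives $b_1=H$. The dependence on $s$ follows from $\Pi\sJ\kappa=0$. Finally, the substitution $(t,\eps)\mapsto(-t,-\eps)$ changes the sign of $\nabla$. Followed by $(u,A)\mapsto(-u,-A)$, it commutes with $S$ and fixes $U^0$. Hence $E_1$ and $\Phi_1$ are even in $t$, and $E_2$ is odd. So $b_2=\Pi E_2=0$.
\end{proof}

\subsection{Adjusting $\Sigma$ to make the current vanish}
Take first $s=0$. We claim that there is a smooth family of embeddings $X_\eps=X+O(\eps^2)$ such that
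\begin{equation}\label{bzero}
\sum_k\eps^kb_k[X_\eps]=0\quad\text{as a formal series, on }\Sigma\cap B_{R+2}.
\end{equation}
The frame of $X_\eps$ is obtained from that of $X$ by projection and orthonormalisation.

For $X_\eps=X$ the sum is $O(\eps^3)$ on this set. Suppose that it equals $\eps^{k+1}w+O(\eps^{k+2})$ there, with $k\geq2$. By unique continuation, we can modify $w$ outside $\overline B_{R+2}$ so that it becomes orthogonal to $\ker\J_\Sigma$. Solve $\J_\Sigma\psi=w$ and add $\eps^k\psi$ to $X_\eps$. On the minimal part, $\eps b_1=\eps H$ changes by $-\eps^{k+1}w+O(\eps^{k+2})$, and the other terms change by $O(\eps^{k+2})$. Induction and Borel's lemma prove the claim.

From now on $U$ and $\omega$ are the series of Lemma \ref{formal} for $X_\eps$, re-expanded in $\eps$. We take $s=\tau s_0$, where $\tau\geq0$, $s_0\geq0$ and $\{s_0>0\}=\Sigma\setminus\overline B_{R+1}$. By \eqref{bzero} and the locality in Lemma \ref{formal}, $\omega$ vanishes over $\Sigma\cap B_{R+1}$.

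\subsection{The reduced operator}
The tangential part of $A$ is $O(\eps)$. Hence \eqref{L} and \eqref{grad} give
\begin{equation}\label{Lexp}
L_U=\sL+\eps L_1+\eps^2L_2+\cdots,
\end{equation}
where $L_1$ contains no derivative in $y$ and $L_2+\Delta_\Sigma$ contains at most one. All coefficients have polynomial growth in $t$. The next lemma is proved in Section \ref{sec:lemmas}.

\begin{lemma}\label{reduced}
We have $\Pi L_1(\psi\sV)=0$ for every normal field $\psi$. There is a symmetric differential operator $\J$ on normal fields, with principal part $-\Delta$, such that for each smooth $\psi$ and suitable $\Psi_1,\Psi_2\in\mathcal S$,
\begin{equation}\label{quasi}
L_U(\psi\sV+\eps\Psi_1+\eps^2\Psi_2)=\eps^2(\J\psi)\sV+O(\eps^3).
\end{equation}
Moreover $\J=\J_0+s$, where $\J_0$ is independent of $s$ and equals $\J_\Sigma$ on $\Sigma\cap B_{R+2}$.
\end{lemma}

By unique continuation, $\int s_0|\psi|^2$ is positive definite on $\ker\J_0$. First order perturbation theory shows that $\J=\J_0+\tau s_0$ is invertible for small $\tau>0$.

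If $\Sigma\cap B_{R+3}$ is stable, then $\J>0$ for large $\tau$. Otherwise there are $\psi_\tau$ with $\|\psi_\tau\|=1$ and $\int\J\psi_\tau\cdot\psi_\tau\leq0$ as $\tau\to\infty$. They are bounded in $H^1$. A weak limit $\psi\neq0$ is supported in $\overline B_{R+1}$ and satisfies $\int\J_\Sigma\psi\cdot\psi\leq0$. By stability it is a Jacobi field on $\Sigma\cap B_{R+3}$. It vanishes on an open subset of each component, which contradicts unique continuation.

We fix $\tau$ so that \emph{$\J$ is invertible, and positive in the stable case}.

\subsection{The global approximation}
By Borel's lemma we realise $U$ and $\omega$ as smooth families in $\eps$, keeping $\omega=0$ over $\Sigma\cap B_{R+1}$. Choose $\delta$ so small that the coordinates are valid for $|t|<3\delta/\eps$. In $\delta/\eps\leq|t|\leq2\delta/\eps$, interpolate between $U$ and $(e^{i\theta},d\theta)$. Then continue by $(1,0)$, using the transition function $e^{i\theta}$. This defines a section and a connection of a Hermitian line bundle over $\R^n$. Such a bundle is trivial, and all our estimates are gauge invariant.

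Let $\Omega=B_{\varrho/\eps}$, where $B_\varrho$ contains the closed $3\delta$-neighbourhood of $\Sigma$. Let $\eta$ be the positive solution of $-\Delta\eta=h(\eta)\eta$ in $\Omega$ with $\eta=0$ on $\partial\Omega$. With $\mathtt d=\operatorname{dist}(\cdot,\partial\Omega)$, standard barriers give
\[
c\min(1,\mathtt d)\leq\eta\leq C\min(1,\mathtt d),\qquad |\nabla^k(1-\eta)|\leq C_ke^{-c\mathtt d}.
\]
We multiply the section by $\eta$ and call the resulting pair $W$. Then
\begin{equation}\label{error}
S(W)=(0,d^*\omega)+O(\eps^\infty)\quad\text{in }\Omega.
\end{equation}
Here $O(\eps^\infty)$ means smaller than any power of $\eps$, together with all covariant derivatives.

\section{Proof of the main results}

We consider $L_W$ in $\Omega$ with the boundary conditions
\begin{equation}\label{BC}
\phi=0,\qquad a\cdot{\bf n}=0,\qquad\iota_{\bf n}da=0.
\end{equation}
This is a self-adjoint elliptic problem. Its form is $Q_W$, defined on the $H^1$ pairs that satisfy the first two conditions. In Section \ref{sec:inv} we prove the following.

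\begin{proposition}\label{gap}
There is $K$ such that, for small $\eps$, the operator $L_W$ has no eigenvalue in $[-\eps^K,\eps^K]$. In the stable case it has none in $(-\infty,\eps^K]$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{local}]
We look for $\Phi$ satisfying \eqref{BC} and
\begin{equation}\label{corrected}
S(W+\Phi)+\Theta_{W+\Phi}\Theta_W^*\Phi=(0,d^*\omega).
\end{equation}
By \eqref{error} this reads $L_W\Phi+N(\Phi)=O(\eps^\infty)$. Here $N$ is a sum of quadratic and cubic terms, with bounded coefficients and at most one derivative.

We work in the covariant Sobolev spaces $H^l$ with $l>n$. The curvature of $W$ is bounded with its derivatives, so product and elliptic estimates in these spaces are uniform in $\eps$. Proposition \ref{gap} gives $\|L_W^{-1}\|_{H^l\to H^{l+2}}\leq C\eps^{-K}$. The contraction principle in the ball of radius $\eps^{K+1}$ and elliptic regularity yield a smooth solution $\Phi=O(\eps^\infty)$.

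Put $U_*=(u_*,A_*)=W+\Phi$ and $\gamma=\Theta_W^*\Phi$. Applying $\Theta_{U_*}^*$ to \eqref{corrected} gives $(-\Delta+|u_*|^2)\gamma=0$. On $\partial\Omega$ we have $j(U_*)=0$ and $\iota_{\bf n}dA_*=0$, hence ${\bf n}\cdot d^*dA_*=0$. The normal component of \eqref{corrected} then gives $\partial_{\bf n}\gamma=0$. Thus $\gamma=0$, and $U_*$ solves \eqref{forced}.

Since $L_{U_*}-L_W$ has order one and coefficients $O(\eps^\infty)$, the operator $L_{U_*}$ is invertible, and it is positive in the stable case. Given $\Psi=(\phi,a)\in H^1_0\times H^1$, solve
\[
(-\Delta+|u_*|^2)\gamma=\Theta_{U_*}^*\Psi,\qquad\partial_{\bf n}\gamma=a\cdot{\bf n}.
\]
Then $\Psi-\Theta_{U_*}\gamma$ lies in the form domain and in $\ker\Theta_{U_*}^*$. Also, $\Theta_{U_*}\gamma$ is a null vector of $q_{U_*}$ because $S_1(U_*)=0$. Therefore $U_*$ is non-degenerate, and strictly stable in the stable case.

For each small $\eps$ we apply Theorem \ref{runge} with $B=B_{(R+1/2)/\eps}$. We obtain a confined solution, stable in the stable case, whose distance from $U_*$ in $C^{m+1}(B_{(R+1/4)/\eps})$ is at most $\eps^{m+n}$, up to gauge. It remains to scale back. Statements (1) and (3) follow from the expansion of $W$ and from $X_\eps=X+O(\eps^2)$. In the coordinates $(y,t)$ the order parameter is $u_0(t)+O(\eps)$ in $C^{m+1}$. The only zero of $u_0$ is non-degenerate, so the zero set is a graph $t=O(\eps)$. This is (2).
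\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The normal bundle of $M$ is a complex line bundle. Its pull-back to a tubular neighbourhood has a tautological section, which trivialises it off $M$. So the bundle and the section extend to $\R^n$, where the bundle is trivial. Hence $M$ is the regular zero set of a smooth map $\R^n\to\C$.

Given $R$, modify this map outside $B_{R+4}$ so that it equals $1$ near infinity and $0$ remains a regular value. Its zero set is a closed framed submanifold that agrees with $M$ in $B_{R+3}$. Apply Theorem \ref{local}, and let $R$ and $m$ tend to infinity slowly enough as $\eps\to0$.
\end{proof}

\section{Invertibility of the gauge-corrected operator}\label{sec:inv}

Away from $\Sigma/\eps$ we need the following estimate, which is proved in Section \ref{sec:lemmas}.

\begin{lemma}\label{outer}
There is $K_0>0$ such that $Q_{(\eta,0)}(\Phi)\geq\eps^{K_0}\|\Phi\|^2$ for small $\eps$ and all $\Phi$ in the form domain.
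\end{lemma}

\begin{proof}[Proof of Proposition \ref{gap}]
Let $K=K_0+3$. Suppose that $L_W\Phi=\mu\Phi$ and $\|\Phi\|=1$ along a sequence $\eps\to0$, with $\mu$ in the excluded interval. The potential is bounded, so $\mu\geq-C$.

\emph{Localisation.} The potential is uniformly positive outside a fixed neighbourhood of $\partial\Omega\cup\eps^{-1}X_\eps(\Sigma)$. Testing the equation with exponential weights shows that $\Phi$ decays exponentially, in $H^2_{\rm loc}$, with the distance from this set. Let $\zeta$ be a cut-off equal to $1$ for $|t|\leq\delta/2\eps$ and supported in $|t|<\delta/\eps$. Both $\zeta\Phi$ and $(1-\zeta)\Phi$ solve the eigenvalue equation up to $O(\eps^\infty)$. On the support of $1-\zeta$, the pair $W$ is gauge equivalent to $(\eta,0)+O(\eps^\infty)$. So Lemma \ref{outer} gives $\|(1-\zeta)\Phi\|=O(\eps^\infty)$.

We now replace $\Phi$ by $\zeta\Phi$, normalised in $L^2(\Sigma\times\R^2,dy\,dt)$. Norms and the product $(\cdot,\cdot)$ below refer to this space. The derivatives of $\Phi$ up to order two with respect to $\partial_t$ and $\eps\nabla_\Sigma$ are bounded in $L^2$, with any polynomial weight in $t$.

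\emph{Compactness.} By \eqref{grad} and \eqref{Lexp},
\[
L_W=\sL+\eps L_1-\eps^2\Delta_\Sigma+\eps^2\mathcal R,\qquad\mathcal R=\mathcal R_0+\mathcal R_1\nabla_\Sigma+\eps\mathcal R_2\nabla_\Sigma^2.
\]
Here $\mathcal R_i$ is a differential operator in $t$ of order at most $2-i$. Its coefficients and their derivatives have polynomial growth, uniformly in $\eps$. One integration by parts and the weighted bounds give $|(\mathcal R\Phi,\Phi)|\leq C(1+\|\nabla_\Sigma\Phi\|)$.

Write $\Phi=\psi_\eps\sV+\Phi^\perp$ with $\psi_\eps=\Pi\Phi$. By Lemma \ref{reduced},
\[
|(L_1\Phi,\Phi)|=|(L_1\Phi,\Phi^\perp)+(\Phi^\perp,L_1^*(\psi_\eps\sV))|\leq C\|\Phi^\perp\|.
\]
We multiply the equation by $\Phi$ and use \eqref{coercive} to get
\[
c\|\Phi^\perp\|^2+\eps^2\|\nabla_\Sigma\Phi\|^2\leq\mu+C\eps\|\Phi^\perp\|+C\eps^2(1+\|\nabla_\Sigma\Phi\|).
\]
Hence $\|\Phi^\perp\|\leq C\eps$, $\|\nabla_\Sigma\Phi\|\leq C$ and $\mu\geq-C\eps^2$. Along a subsequence, $\psi_\eps\to\psi_0\neq0$ in $L^2(\Sigma)$ and $\mu/\eps^2\to\mu_0\leq0$. If $|\mu|\leq\eps^K$, then $\mu_0=0$.

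\emph{The limit equation.} The operator $L_W$ is symmetric for the Euclidean measure $\eps^{2-n}(1+O(\eps+\eps|t|))\,dy\,dt$. Testing the equation against the pair in \eqref{quasi} and dividing by $\eps^2$, we obtain
\[
\int_\Sigma\psi_0\cdot\J\psi=\mu_0\int_\Sigma\psi_0\cdot\psi\qquad\text{for all smooth }\psi.
\]
So $\mu_0$ is an eigenvalue of $\J$, contrary to the choice of $\tau$.
\end{proof}

\section{Approximation by entire solutions}

Here we prove Theorem \ref{runge}. The parameter $\eps$ no longer appears. Let $U_*=(u_*,A_*)$ be the given solution, in a gauge with $d^*A_*=0$. By the maximum principle $|u_*|\leq1$. Order parameters and currents on $\Omega$ are extended by zero, and $\Gamma$ is the fundamental solution of $-\Delta$ in $\R^n$.

\subsection{Polynomial applied fields}
The current $j(U_*)$ is Lipschitz and divergence free in $\R^n$. The applied potential
\[
P=A_*-\Gamma*j(U_*)\in C^2(\overline\Omega)
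\]
therefore satisfies $d^*P=0$ and $-\Delta P=d^*\omega$ in $\Omega$. The following lemma, proved in Section \ref{sec:lemmas}, is the only place where we use $n\geq4$.

\begin{lemma}\label{fields}
Given $l\geq1$, there are $P_k\in\mathcal P$, Lipschitz functions $0\leq\chi_k\leq1$ and numbers $\delta_k\to0$ such that:
\begin{enumerate}
\item $P_k\to P$ uniformly on $\overline B$;
\item $\chi_k\to1$ in $H^1(\Omega)$ and $\chi_k(P_k-P)\to0$ in $L^2(\Omega)$;
\item every $v$ with $\|v\|_k^2:=\int_{\R^n}|\nabla^{P_k}v|^2+|v|^2<\infty$ satisfies
\[
\int_{\R^n\setminus\Omega}(1+|x|)^{2l}|v|^2\leq\delta_k\|v\|_k^2.
\]
\end{enumerate}
\end{lemma}

We record a consequence. If $\|v_k\|_k\leq C$, then along a subsequence
\begin{equation}\label{compact}
v_k\to v\text{ in }L^2(\R^n),\qquad v\in H^1_0(\Omega),\qquad\nabla^{P_k}v_k\rightharpoonup\nabla^Pv\text{ in }L^2(\Omega).
\end{equation}
Indeed, $v_k\to0$ outside $\Omega$ by (3). By the diamagnetic inequality, $|v_k|$ is bounded in $H^1(\R^n)$, hence in $L^{2n/(n-2)}$. By (2),
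\[
\nabla(\chi_kv_k)=\chi_k\nabla^{P_k}v_k+i\chi_kP_kv_k+v_k\nabla\chi_k
\]
is bounded in $L^1(\Omega)$. So a subsequence of $v_k$ converges almost everywhere and in $L^2$. The same identity identifies the weak limit of $\nabla^{P_k}v_k$, and thus $v\in H^1(\Omega)$. Its trace is zero because $|v|\in H^1(\R^n)$ vanishes outside $\Omega$.

\subsection{The limit problem as a fixed point}
Let $\mathcal Y$ be the space of continuous 1-forms $b$ on $\R^n$ with $b=o(|x|^l)$ at infinity, normed by $\sup(1+|x|)^{-l}|b|$. Put $\mathcal X=L^2(\R^n,\C)\times\mathcal Y$ and $z_*=(u_*,\Gamma*j(U_*))$.

Fix a smooth bounded map $T\colon\C\to\C$ of the form $Tv=\vartheta(|v|)v$, with $0<\vartheta\leq1$, $Tv=v$ for $|v|\leq2$, and $|Tv|\geq2$ for $|v|\geq 2$. Set
\[
\sigma(v)=\int_\Omega\br{v,iu_*},\qquad G(v)=\big(1+h(Tv)+i\sigma(v)\big)Tv.
\]
The term $\sigma$ serves to fix the constant phase. For $z=(v,b)\in\mathcal X$, let $u\in H^1_0(\Omega)$ solve $(-\Delta^{P+b}+1)u=G(v)$ in $\Omega$, and define
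\begin{equation}\label{T}
\T(z)=\big(u,\ \Gamma*j(u,P+b)+\mathcal F(z-z_*)\big).
\end{equation}
Here $\mathcal F\colon\mathcal X\to\mathcal P$ is a bounded linear map of finite rank, to be chosen. The integer $l$ is then taken larger than the degrees in its range. Clearly $\T(z_*)=z_*$.

\begin{proposition}\label{index}
For a suitable $\mathcal F$, the map $\T$ is compact and $z_*$ is an isolated fixed point of Leray--Schauder index $\pm1$.
\end{proposition}

\begin{proof}
By $W^{1,p}$ estimates with $p>n$, the map $\T$ is continuous and compact from $\mathcal X$ to $\mathcal X_0=C_0(\Omega)\times\mathcal Y$. It is also smooth on $\mathcal X_0$. By the commutativity property of the index \cite{GD}, it suffices to make $I-\T'(z_*)$ injective on $\mathcal X_0$.

Let $\Phi=(\phi,b)$ be in the kernel, and let $j_\Phi=j'(U_*)\Phi$. Then
\[
S_1'(U_*)\Phi=i\sigma(\phi)u_*,\qquad b=\Gamma*j_\Phi+\mathcal F\Phi.
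\]
Recall that $q_{U_*}(\Phi,\Theta_{U_*}\gamma)=0$ for all $\gamma$. The choice $\gamma=1$ gives $\sigma(\phi)=0$, so $S_1'(U_*)\Phi=0$. General $\gamma$ then gives $d^*j_\Phi=0$ in $\R^n$.

Let $\mathcal K$ be the kernel for $\mathcal F=0$. It has finite dimension and does not depend on $l$. We claim that
\begin{equation}\label{observe}
\Phi\in\mathcal K\ \text{ and }\ \int j_\Phi\cdot p=0\text{ for all }p\in\mathcal P\quad\Longrightarrow\quad\Phi=0.
\end{equation}
For $x\notin\overline\Omega$, the 1-forms $d^*(\Gamma(x-\cdot)\,dy^i\wedge dy^{i'})$ are harmonic and co-closed near $\overline\Omega$. Expanding in homogeneous polynomials, we see that they are uniform limits on $\overline\Omega$ of elements of $\mathcal P$. Their pairings with $j_\Phi$ are the components of $db(x)$, so $db=0$ outside $\Omega$. Since $d^*db=j_\Phi$ in $\R^n$, we get
\[
\int_\Omega db\cdot da=\int_\Omega j_\Phi\cdot a\qquad\text{for all }a\in H^1(\Omega).
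\]
Thus $\Phi$ is a null vector of $q_{U_*}$, and $\Phi=\Theta_{U_*}\gamma$ in $\Omega$ by non-degeneracy. Now $b$ is closed and co-closed in $\R^n$ and decays, so $b=0$. Then $\gamma$ is constant, and it vanishes because $\sigma(\phi)=0$. This proves \eqref{observe}.

Let $\Phi^1,\dots,\Phi^d$ be a basis of $\mathcal K$. By \eqref{observe} there are $p_1,\dots,p_d\in\mathcal P$ with $\int j_{\Phi^i}\cdot p_{i'}=\delta_{ii'}$. Choose functionals $\ell_i$ with $\ell_i(\Phi^{i'})=\delta_{ii'}$, given by integration against compactly supported smooth pairs. Set $\mathcal F=\sum_i\ell_i(\cdot)\,p_i$.

Let $\Phi=(\phi,b)$ be in the kernel for this $\mathcal F$. The form $q_{U_*}$ without its term $|da|^2$ is symmetric, and both $\Phi$ and $\Phi^i$ are annihilated by $S_1'(U_*)$. Hence
\[
\int j_\Phi\cdot(\Gamma*j_{\Phi^i})=\int j_{\Phi^i}\cdot b=\int j_{\Phi^i}\cdot(\Gamma*j_\Phi)+\ell_i(\Phi).
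\]
So $\ell_i(\Phi)=0$ for all $i$. This gives first $\Phi\in\mathcal K$ and then $\Phi=0$.
\end{proof}

\subsection{Existence of entire solutions}
Define $\T_k$ by \eqref{T} with $P_k$ in place of $P$, where now $u$ solves
\begin{equation}\label{resolvent}
(-\Delta^{P_k+b}+1)u=G(v)\quad\text{in }\R^n,\qquad\|u\|_k<\infty.
\end{equation}
Let $(v,b)$ range in a bounded subset of $\mathcal X$, and let $k$ be large. By Lemma \ref{fields}(3), replacing $P_k$ by $P_k+b$ in $\|\cdot\|_k$ gives a uniformly equivalent norm. So \eqref{resolvent} has a unique solution, which depends continuously on $(v,b)$, and $\|u\|_k\leq C$.

Kato's inequality gives $\|u\|_\infty\leq\|G(v)\|_\infty\leq C$. Testing \eqref{resolvent} with $\zeta^2u$, for a cut-off $\zeta$, gives $\int_{B_r(x)}|\nabla^{P_k+b}u|^2\leq Cr^{n-2}$ for $r\leq1$. Thus $j=j(u,P_k+b)$ satisfies
\begin{equation}\label{morrey}
\|j\|_{L^1}+\|j\|_{L^2}\leq C,\qquad\int_{B_r(x)}|j|\leq Cr^{n-1},\qquad\int_{B_r(x)}\Gamma(x-\cdot)|j|\leq Cr.
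\end{equation}
These constants do not depend on $k$. It follows that the forms $\Gamma*j$ are bounded and equicontinuous, hence precompact in $\mathcal Y$. It also follows that $\Gamma*j$ converges uniformly whenever such currents converge in $L^1$. With Lemma \ref{fields}(3) and Rellich's theorem, this shows that each $\T_k$ is continuous and compact. With \eqref{compact}, it shows that $\T_k(z_k)$ has a convergent subsequence whenever $z_k$ is bounded.

We claim that
\begin{equation}\label{conv}
z_k\to z\quad\Longrightarrow\quad\T_k(z_k)\to\T(z).
\end{equation}
Write $z_k=(v_k,b_k)$ and $z=(v,b)$. Let $u_k$ solve \eqref{resolvent}, and let $u$ be a limit as in \eqref{compact}. For $\phi\in C_c^\infty(\Omega)$, Lemma \ref{fields}(2) gives $\nabla^{P_k+b_k}(\chi_k\phi)\to\nabla^{P+b}\phi$ in $L^2$. Testing with $\chi_k\phi$ shows that $u$ is the first component of $\T(z)$. Moreover,
\[
\int_{\R^n}|\nabla^{P_k+b_k}u_k|^2+|u_k|^2=\int\br{G(v_k),u_k}\ \to\ \int\br{G(v),u}=\int_\Omega|\nabla^{P+b}u|^2+|u|^2.
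\]
So the covariant gradients converge strongly in $L^2(\R^n)$, and the currents converge in $L^1$. This proves \eqref{conv}.

Take a closed ball in $\mathcal X$ centred at $z_*$ that contains no other fixed point of $\T$. For large $k$, no convex combination of $\T_k$ and $\T$ has a fixed point on its boundary. Otherwise a subsequence of such points would converge, and by \eqref{conv} the limit would be fixed by $\T$. By Proposition \ref{index} and homotopy invariance, $\T_k$ has a fixed point $(u_k,b_k)$ in the ball. The same compactness argument gives $(u_k,b_k)\to z_*$.

Put $A_k=P_k+b_k$ and $U_k=(u_k,A_k)$. Testing \eqref{resolvent} with $iu_k$ gives $\sigma(u_k)\int\br{Tu_k,u_k}=0$, so $\sigma(u_k)=0$. By Kato's inequality, the function $(|u_k|-1)_+\in H^1(\R^n)$ is subharmonic, hence zero. Therefore $S_1(U_k)=0$, and $j_k=j(U_k)$ is divergence free. Since $A_k-\Gamma*j_k\in\mathcal P$, we obtain $d^*A_k=0$ and $d^*dA_k=j_k$.

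Thus $U_k$ is an entire solution, smooth by elliptic regularity. It is confined, since $j_k\in L^1\cap L^2$ implies $\nabla(\Gamma*j_k)\in L^2$. On $B$ we have $A_k\to A_*$ uniformly and $u_k\to u_*$ in $L^2$. Interior estimates upgrade this to convergence in $C^\infty_{\rm loc}(B)$.

\subsection{Stability}
Assume that $U_*$ is strictly stable and that, along a subsequence, $q_{U_k}(\phi,a)<0$ for some compactly supported pair depending on $k$. Subtract $\Theta_{U_k}\gamma$, with $\gamma=\Gamma*d^*a+\text{const}$. This does not change $q_{U_k}$, as one sees by cutting off $\gamma$ and using $u_k,\nabla^{A_k}u_k\in L^2$. After normalising, we have pairs $(\phi_k,a_k)$, with $a_k$ decaying at infinity, such that
\[
q_{U_k}(\phi_k,a_k)<0,\quad d^*a_k=0,\quad\int\br{\phi_k,iu_k}=0,\quad\|\phi_k\|^2+\|\nabla a_k\|^2=1.
\]
In particular $\|da_k\|=\|\nabla a_k\|$. Along a subsequence, $a_k\to a$ in $L^2_{\rm loc}$ and weakly in $L^{2n/(n-2)}$. Since $u_k\to u_*$ in $L^n(\R^n)$, we get $a_ku_k\to au_*$ in $L^2$.

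Testing $S_1(U_k)=0$ with $|a_k|^2u_k$ shows that $a_k\cdot\nabla^{A_k}u_k$ is bounded in $L^2$. As the covariant gradients converge strongly, its weak limit is $a\cdot\nabla^{A_*}u_*$. Now \eqref{q} gives $\|\phi_k\|_k\leq C$, so $\phi_k\to\phi$ as in \eqref{compact}. The first and last terms of \eqref{q} are lower semicontinuous, and the others converge. Hence
\[
q_{U_*}(\phi,a)+\int_{\R^n\setminus\Omega}|da|^2\leq0.
\]
By strict stability, $(\phi,a)=\Theta_{U_*}\gamma$ in $\Omega$ and $da=0$ in $\R^n$. Since $d^*a=0$ and $a\in L^{2n/(n-2)}$, we get $a=0$. Then $\gamma$ is constant, and $\sigma(\phi)=0$ gives $\phi=0$. But now \eqref{q} yields
\[
q_{U_k}(\phi_k,a_k)\geq\|\nabla a_k\|^2-o(1)=1-o(1),
\]
a contradiction. This completes the proof of Theorem \ref{runge}. \qed

\section{Proofs of Lemmas \ref{reduced}--\ref{fields}}\label{sec:lemmas}

\subsection{Proof of Lemma \ref{reduced}}
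We identify $\J$ through the rigid motions. Let $\xi$ be a Killing field of $\R^n$, and let $\hat\xi(x)=\xi(\eps x)$. Consider
\[
Z=(\nabla^A_{\hat\xi}u,\ \iota_{\hat\xi}dA)=\mathcal L_{\hat\xi}U-\Theta_U(A\cdot\hat\xi)=\xi^\perp\sV+O(\eps),
\]
a formal series with coefficients in $\mathcal S$. Differentiating $S(U)=(0,d^*\omega)$ along $\hat\xi$ and using \eqref{gauge}, we get $S'(U)Z=(0,\mathcal L_{\hat\xi}d^*\omega)$. Solve $(-\Delta+|u|^2)\gamma=\Theta_U^*Z$ order by order, and note that $\gamma=O(\eps)$. Then $Z-\Theta_U\gamma=\xi^\perp\sV+\eps Z_1+\cdots$ satisfies
\begin{equation}\label{killing}
L_U(Z-\Theta_U\gamma)=(0,\mathcal L_{\hat\xi}d^*\omega)=:\eps Y_1+\eps^2Y_2+\cdots.
\end{equation}
With $\xi^\alpha=\xi\cdot\nu_\alpha$, we have $Y_1=\xi^\alpha H^\beta\sJ(\partial_\alpha\partial_\beta\kappa)$. Moreover $Y_2$ depends on $s$ only through the summand $s\,\xi^\alpha\sJ(\partial_\alpha\kappa)$.

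By \eqref{pairing} and parity, $\Pi Y_1=0$. The order $\eps$ of \eqref{killing} reads $\sL Z_1+L_1(\xi^\perp\sV)=Y_1$, so $\Pi L_1(\xi^\perp\sV)=0$. Since $L_1$ has no derivative in $y$ and $\xi^\perp(y)$ is arbitrary, the first assertion follows.

We may now define
\[
\Psi_1=-\sL^{-1}L_1(\psi\sV),\qquad\J\psi=\Pi\big(L_2(\psi\sV)+L_1\Psi_1\big),
\]
and $\Psi_2=\sL^{-1}\big((\J\psi)\sV-L_2(\psi\sV)-L_1\Psi_1\big)$. Then \eqref{quasi} holds. By \eqref{Lexp} the principal part of $\J$ is $-\Delta$. Symmetry follows from that of $L_U$, by pairing two of the pairs in \eqref{quasi}.

The order $\eps^2$ of \eqref{killing} gives
\[
\J\xi^\perp=\Pi(Y_2-L_1\sL^{-1}Y_1).
\]
By Lemma \ref{formal}, $L_1$ is independent of $s$, and $s$ enters $L_2$ through a term without derivatives in $y$. So $\J-\J_0$ has order zero. The last formula shows that it maps $\xi^\perp$ to $s\xi^\perp$, whence $\J=\J_0+s$.

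For $s=0$, the form $\omega$ vanishes over $\Sigma\cap B_{R+2}$, so $\J_0\xi^\perp=0=\J_\Sigma\xi^\perp$ there. The operator $\J_0-\J_\Sigma$ has order at most one, and the fields $\xi^\perp$ realise every 1-jet of a normal field at any point. Hence $\J_0=\J_\Sigma$ on that set. \qed

\subsection{Proof of Lemma \ref{outer}}
By density we may assume that $\phi$ has compact support. Write $\phi=\eta(w+i\vartheta)$ with $w,\vartheta$ real. The equation for $\eta$ gives
\[
Q:=Q_{(\eta,0)}(\phi,a)=\int_\Omega\eta^2|\nabla w|^2+\lambda\eta^4w^2+\eta^2|d\vartheta-a|^2+|da|^2+(d^*a+\eta^2\vartheta)^2.
\]
In this proof $\lesssim$ allows a factor $C\eps^{-C}$. The function $\eta$ is comparable, up to such factors, to the first Dirichlet eigenfunction of $\Omega$. The gap between the first two Dirichlet eigenvalues of a ball therefore gives
\[
\inf_{c\in\R}\|\eta(v-c)\|\lesssim\|\eta\nabla v\|.
\]
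Applied to $w$, together with the term $\eta^4w^2$, this yields $\|\eta w\|\lesssim Q^{1/2}$.

Decompose $a=a_0+d\gamma$, with $d^*a_0=0$ and $a_0\cdot{\bf n}=\partial_{\bf n}\gamma=0$. On a ball, $\|a_0\|\lesssim\|da\|$. Hence $\|\eta\,d(\vartheta-\gamma)\|\lesssim Q^{1/2}$. After adding a constant to $\gamma$, we have $\|\eta(\vartheta-\gamma)\|\lesssim Q^{1/2}$. The last term of $Q$ then gives $\|(-\Delta+\eta^2)\gamma\|\lesssim Q^{1/2}$.

Multiply by $\gamma$, integrate, and use $\|\gamma\|\lesssim\|d\gamma\|+\|\eta\gamma\|$. We obtain $\|d\gamma\|+\|\eta\gamma\|\lesssim Q^{1/2}$. Therefore $\|a\|+\|\eta\vartheta\|\lesssim Q^{1/2}$. \qed

\subsection{Proof of Lemma \ref{fields}}
We use a standard confinement inequality. If $F=dA$ is nowhere zero on an open set $O$ and $|\nabla F|\leq D|F|$ there, then
\begin{equation}\label{confine}
\int|F||v|^2\leq C_n\int|\nabla^Av|^2+D^2|v|^2\qquad\text{for }v\in C_c^\infty(O).
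\end{equation}
To see this, write $|F||v|^2=\sum_{p<q}\frac{F_{pq}}{|F|}\br{i[\nabla^A_p,\nabla^A_q]v,v}$ and integrate by parts. By density it suffices to prove (3) for $v\in C_c^\infty(\R^n)$. We make a sequence of choices, each of which leaves an arbitrarily small error.

\emph{Step 1. The harmonic part.} The form $P-d^*(\Gamma*\omega)$ is harmonic and co-closed in $\Omega$, and continuous up to the boundary. Dilating slightly and truncating its expansion in homogeneous polynomials, we approximate it uniformly on $\overline\Omega$ by some $P'\in\mathcal P$.

\emph{Step 2. Moving the current to a thin set.} Write $\omega=\sum_{p<q}\omega_{pq}\,dx^p\wedge dx^q$. For each pair $p<q$, choose two further indices $p',q'$, which is possible as $n\geq4$. For $\delta>0$, let $\mathfrak m_{pq}$ be $\delta^2$ times the area measure on the planes $\{(x_{p'},x_{q'})\in\delta\mathbb Z^2\}$. Put $\omega^\delta=\sum\omega_{pq}\mathfrak m_{pq}\,dx^p\wedge dx^q$. Since $\mathfrak m_{pq}$ is invariant in the directions $x_p$ and $x_q$,
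\[
d^*\omega^\delta=\sum_{p<q}(\partial_q\omega_{pq}\,dx^p-\partial_p\omega_{pq}\,dx^q)\,\mathfrak m_{pq}.
\]
On a two-dimensional square $I$ of side $\delta$ and centre $x_I$, the Sobolev and Poincar\'e inequalities give
\[
\Big|\delta^2w(x_I)-\int_Iw\Big|\leq C\delta^2\big(\|\nabla w\|_{L^2(I)}+\delta\|\nabla^2w\|_{L^2(I)}\big).
\]
We sum over $O(\delta^{-2})$ squares and integrate in the other variables. This gives $\|d^*\omega^\delta-d^*\omega\|_{H^{-2}}\leq C\delta$. The supports lie in $\operatorname{supp}\omega$. Hence $d^*(\Gamma*\omega^\delta)\to d^*(\Gamma*\omega)$ in $L^2(\Omega)$ and uniformly on $\overline B$. Fix $\delta$ small.

Let $B'\supset\overline B$ be an open ball that misses $\operatorname{supp}\omega$. Let $\mathcal Z$ be the union of the finitely many planes above that meet $\operatorname{supp}\omega$, with $B'$ removed. Then $\Gamma*\omega^\delta$ is harmonic off $\mathcal Z$. Since the planes have codimension 2, logarithmic cut-offs give a function $0\leq\chi\leq1$ with $\|1-\chi\|_{H^1(\Omega)}$ arbitrarily small. It vanishes on $\mathcal Z_r=\{\operatorname{dist}(\cdot,\mathcal Z)<r\}$ for some $r>0$, and we may take $\mathcal Z_r$ disjoint from $\overline B$.

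\emph{Step 3. A field that confines at infinity.} For $n\geq5$, with indices taken modulo $n$, set
\[
G_N=\sum_{p=1}^n\mathrm{Re}(x_p+ix_{p+1})^N\,dx^{p+2},\qquad\rho(x)=\max_p|x_p+ix_{p+1}|.
\]
The $2n$ pairs $\{p,p+2\}$ and $\{p+1,p+2\}$ are distinct, so the summands of $dG_N$ are pointwise orthogonal. For $n=4$ we use coordinates $(z_1,z_2)\in\C^2$ and set
\[
G_N=\mathrm{Re}(z_1^N\,dz_2+z_2^N\,d\bar z_1),\qquad\rho=\max(|z_1|,|z_2|).
\]
Now one summand of $dG_N$ is self-dual and the other is anti-self-dual. In both cases $G_N\in\mathcal P$ and
\begin{equation}\label{GN}
|dG_N|\geq cN\rho^{N-1},\qquad|\nabla dG_N|\leq CN^2\rho^{N-2}.
\end{equation}
Also $G_N\to0$ in $C^\infty_{\rm loc}(\{\rho<1\})$ as $N\to\infty$. Composing $G_N$ and $\rho$ with a fixed dilation, we may assume that $\overline\Omega\subset\{\rho<1\}$.

\emph{Step 4. Runge approximation.} By Vitali's theorem, we can choose finitely many disjoint closed balls $D_i\subset\{\rho<1\}\setminus\overline\Omega$, smaller concentric balls $D_i'$, and $\tau\in(0,1)$, such that
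\[
\mathcal E=\{\rho<1+2\tau\}\setminus\Big(\Omega\cup\bigcup_iD_i'\Big)
\]
has arbitrarily small measure. The Sobolev and diamagnetic inequalities give, for any $A$,
\begin{equation}\label{small}
\int_{\mathcal E}(1+|x|)^{2l}|v|^2\leq C|\mathcal E|^{2/n}\int|\nabla^Av|^2.
\end{equation}

The compact set $\mathcal C=(\overline\Omega\setminus\mathcal Z_r)\cup\bigcup_iD_i$ has connected complement. Indeed, a point of $\mathcal Z_r$ can be moved inside $\mathcal Z_r$, parallel to one of the planes and away from $B'$, until it leaves $\overline\Omega$. And the complement of finitely many disjoint closed balls is connected. The same holds if we enlarge all the balls slightly and halve $r$.

By the Runge--Walsh theorem \cite[\S2.6]{AG}, a function that is harmonic near a compact set with connected complement is a uniform limit of harmonic polynomials on that set. We apply this, on the enlarged set, to the coefficients of the 2-form equal to $\Gamma*\omega^\delta$ near $\overline\Omega\setminus\mathcal Z_r$ and to $\Lambda x_1x_3\,dx^2\wedge dx^3$ near each $D_i$. Here $\Lambda$ is a large constant. By interior estimates we obtain a harmonic polynomial 2-form $\Xi$ that approximates it in $C^3(\mathcal C)$ as well as we wish. Put
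\[
\widehat P=P'+d^*\Xi+G_N\in\mathcal P,
\]
where $N$ is chosen last and large.

On $\overline\Omega\setminus\mathcal Z_r$, the form $\widehat P$ is uniformly close to $P'+d^*(\Gamma*\omega^\delta)$. With Steps 1 and 2, this gives (1) and (2).

On $D_i$ we have $d\widehat P=\Lambda\,dx^1\wedge dx^2+O(1)$ in $C^1$, with a bound independent of $\Lambda$. Applying \eqref{confine} to $v$ times a cut-off, we get
\[
\sum_i\int_{D_i'}(1+|x|)^{2l}|v|^2\leq\frac C\Lambda\int|\nabla^{\widehat P}v|^2+|v|^2,
\]
where $C$ does not depend on $\Lambda$ or $N$.

On $\{\rho>1+\tau\}$ and for large $N$, the form $G_N$ dominates the fixed polynomial $P'+d^*\Xi$. By \eqref{GN} we have $|d\widehat P|\geq cN\rho^{N-1}$ and $|\nabla d\widehat P|\leq CN|d\widehat P|$ there. Applying \eqref{confine} to $v$ times a fixed cut-off gives
\[
\int_{\{\rho\geq1+2\tau\}}(1+|x|)^{2l}|v|^2\leq C_\tau N(1+2\tau)^{2l+1-N}\int|\nabla^{\widehat P}v|^2+|v|^2.
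\]
The last two estimates and \eqref{small} prove (3). \qed

\end{document}
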